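\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\title{Exotic $2$-spheres in the $4$-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many smoothly embedded $2$-spheres in the standard $4$-sphere which are topologically isotopic but pairwise not smoothly isotopic. Their exteriors are not even diffeomorphic. The common topological type can be the $3$-twist-spun trefoil, or its connected sum with any $2$-knot. The same construction gives infinitely many smooth structures on $S^1\times Y$ for every spherical $3$-manifold $Y$ whose fundamental group has order divisible by four.
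\end{abstract}

\maketitle

\section{Introduction}

This paper compares the smooth and topological classifications of knotted $2$-spheres. Manifolds and embeddings are smooth throughout, and $S^4$ always has its standard smooth structure. A \emph{$2$-knot} is an oriented $2$-sphere embedded in $S^4$. A \emph{topological isotopy} is an ambient isotopy through homeomorphisms.

Gabai's light bulb theorem \cite{gabai} says that homotopic spheres with a common transverse sphere are smoothly isotopic, provided the ambient fundamental group has no $2$-torsion. Miller \cite{miller} showed that if only one of the spheres has a transverse sphere, then they are still concordant. Under further hypotheses the exterior of her concordance is an $s$-cobordism, and Freedman's theory turns it into a homeomorphism of pairs. We show that a last step of this kind can lose smooth information even for $2$-spheres in $S^4$.

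\begin{definition}[Exotic surfaces]
Two surfaces in a $4$-manifold form an \emph{exotic pair} if they are topologically isotopic but not smoothly isotopic.
\end{definition}

Exotic orientable surfaces are known in many closed $4$-manifolds with nonzero second homology \cite{fs,kr}, and in $B^4$ with knotted boundary \cite{jmz,hayden}. Finashin, Kreck and Viro \cite{fkv} found exotic nonorientable surfaces in $S^4$. The closest predecessor of this paper is the following theorem of Miyazawa.

\begin{theorem}[\cite{miyazawa}]\label{miyazawathm}
There are infinitely many projective planes in $S^4$ which are topologically isotopic to a standard one and pairwise not smoothly isotopic.
\end{theorem}

Whether $S^4$ contains an exotic pair of \emph{orientable} surfaces is a long-standing question; see the introduction of \cite{cg} for a recent statement. Our first theorem answers it, with spheres.

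\begin{theorem}\label{easytheorem}
There are infinitely many $2$-knots which are topologically isotopic to the $3$-twist-spun trefoil and whose exteriors are pairwise nondiffeomorphic.
\end{theorem}

The group of the $3$-twist-spun trefoil has commutator subgroup the quaternion group $Q_8$. What we use is that $Q_8$ has an element of order four, and Theorem \ref{easytheorem} is a special case of the next statement.

\begin{theorem}\label{maintheorem}
Let $J$ be a $2$-knot satisfying either of the following conditions.
\begin{enumerate}[\normalfont(i)]
\item The commutator subgroup of $\pi_1(S^4\setminus J)$ is finite and contains an element of order four.
\item $J$ is the connected sum of the $3$-twist-spun trefoil and an arbitrary $2$-knot.
\end{enumerate}
Then there are infinitely many $2$-knots which are topologically isotopic to $J$ and whose exteriors are pairwise nondiffeomorphic.
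\end{theorem}

The method needs torsion in the knot group, so it does not decide whether a topologically unknotted sphere is smoothly unknotted. It does apply to closed manifolds. In Theorem \ref{closedtheorem} we find infinitely many smooth structures on $S^1\times L(4,1)$, and on the product of a circle with the Poincar\'e homology sphere.

Our knots are satellites formed along a loop of order four. We distinguish them using real Seiberg--Witten theory \cite{tw,nakamura,baraglia} on a finite cover. The idea of using the mapping degree of the real Seiberg--Witten map is Miyazawa's, as is the discovery that the pretzel knot $P(-2,3,7)$ makes this degree nontrivial. The new points are that the degree survives in the unbranched covers associated to a loop of order four, and that there is a $2$-knot in the standard $S^4$ which has nontrivial degree but is topologically invisible along such a loop.

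\subsection*{Organization}\leavevmode

{\bf Section \ref{ordertwo}:} We recall the satellite construction and use Theorem \ref{miyazawathm} to motivate what follows.

{\bf Section \ref{degreesec}:} We develop the invariant in the form that we need.
\begin{itemize}
\item[]{\bf Subsection \ref{defsec}:} The degree of a free involution.
\item[]{\bf Subsection \ref{gluesec}:} A product formula along $S^1\times S^2$.
\item[]{\bf Subsection \ref{knotsec}:} The degree of a $2$-knot, and one computation.
\end{itemize}

{\bf Section \ref{proofsec}:} We construct the knots and prove Theorems \ref{easytheorem} and \ref{maintheorem}.

{\bf Section \ref{closedsec}:} We treat closed $4$-manifolds.

\section{A model case: loops of order two}\label{ordertwo}

\begin{notation}
For a $2$-knot $K$, write $E(K)$ for the exterior, $\pi(K)$ for its fundamental group, and $\mu$ for a meridian. We have $\partial E(K)=S^1\times S^2$, and we set
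\[M(K)=E(K)\cup (S^1\times B^3).\]
This is a spin homology $S^1\times S^3$ with fundamental group $\pi(K)$. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$, so $E(K)$ determines $M(K)$ up to diffeomorphism.
\end{notation}

We will use two standard facts. First, $M(K\#K')=E(K)\cup_{S^1\times S^2}E(K')$. Second, for a prime $\ell$, the $\ell^r$-fold cyclic cover of $E(K)$ has the $\Z/\ell$-homology of a circle, and hence also the rational homology of a circle.

\begin{construction}[Satellites; compare \cite{kanenobu}]\label{satellite}
Let $\gamma$ be a framed loop in the interior of an oriented $4$-manifold $W$, and let $K$ be a $2$-knot. Set
\[W[K]=(W\setminus\nu(\gamma))\cup_{S^1\times S^2}E(K),\]
so that $\mu$ is identified with a parallel of $\gamma$.

Suppose $W=E(J)$ for a $2$-knot $J$. The loop $\gamma$ is unknotted in $S^4$, and we frame it so that $S^4\setminus\nu(\gamma)=D^2\times S^2$ with the product structure on its boundary. Then $(S^4\setminus\nu(\gamma))\cup E(K)$ is the standard $S^4$. It contains the image of $J$, which is a $2$-knot $J[K]$ with exterior $E(J)[K]$.
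\end{construction}

If $\gamma$ has finite order $m$ in $\pi_1(W)$, then $\pi(K)$ contributes to $\pi_1(W[K])$ only through $\pi(K)/\nc{\mu^m}$. This quotient can be cyclic for nontrivial $K$.

Theorem \ref{miyazawathm} fits this pattern with $m=2$. Let $P$ be a standard projective plane. Then $P\#K$ is the satellite of $P$ along its meridian, which has order two. Miyazawa takes $K$ to be the roll-spin of $P(-2,3,7)$, for which $\pi(K)/\nc{\mu^2}=\Z/2$. He detects $K$ using the covering involution of the double branched cover, which lifts to the spin structure with square $-1$.

To do the same for a sphere $J$, we look for an involution of an unbranched cover of $M(J)$ which rotates a lift of $\gamma$. Now the quotient is spin. A double cover of a spin manifold has a spin structure on which the deck transformation lifts with square $-1$ exactly when the cover extends to a $\Z/4$-cover. (We use only the implication proved in Lemma \ref{oddlemma}.) So $\gamma$ must map to a generator of $\Z/4$, and cannot have order two. This is why we use a loop of order four, and why we need a new companion $K$, satisfying $\pi(K)/\nc{\mu^4}=\Z/4$.

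\section{The real Seiberg--Witten degree}\label{degreesec}

The invariant of this section is Miyazawa's degree \cite{miyazawa}, taken for free involutions. The underlying equations are Nakamura's $\mathrm{Pin}^-(2)$-monopole equations \cite{nakamura}. We define the invariant as a Leray--Schauder degree, which keeps the gluing argument short. See \cite{km} for Seiberg--Witten theory and \cite[Ch. 2]{deimling} for degree theory.

\subsection{The degree of a free involution}\label{defsec}

\begin{definition}
A \emph{real spin manifold} is a compact connected oriented $4$-manifold $X$, together with a free orientation-preserving involution $\iota$ and a spin structure to which $\iota$ has a lift $\hat\iota$ with $\hat\iota^2=-1$. It is \emph{admissible} if $X$ is closed, $b_2(X)=0$, and $\iota$ acts trivially on $H^*(X;\R)$.
\end{definition}

\begin{lemma}\label{oddlemma}
Let $\overline X$ be a closed spin $4$-manifold with $\chi(\overline X)=0$. Let $\widehat X\to\overline X$ be a connected regular $\Z/4$-cover with $b_1(\widehat X)=b_1(\overline X)=1$. Then the intermediate double cover $X$, with its deck transformation, has a spin structure making it an admissible real spin manifold.
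\end{lemma}

\begin{proof}
By transfer, $b_1(X)=1$. Both $X$ and $\overline X$ have Euler characteristic zero, so both have Betti numbers $1,1,0,1,1$. Hence the deck transformation $\iota$ acts trivially on $H^*(X;\R)$.

The spin structure pulled back from $\overline X$ carries a lift of $\iota$ with square $+1$. Twist this spin structure by the principal $\{\pm1\}$-bundle $\widehat X\to X$. A generator of $\Z/4$ lifts $\iota$ to this bundle with square $-1$. The product of the two lifts is the required $\hat\iota$.
\end{proof}

Let $X$ be admissible, and choose an $\iota$-invariant metric. The spinor bundles $S^\pm$ carry a quaternionic structure $j$. It is antilinear, and it commutes with $\hat\iota$, with the Dirac operator $D$, and with Clifford multiplication by real forms. Thus $I=j\hat\iota$ is an antilinear involution on spinors. Let $I$ act on imaginary-valued forms by $-\iota^*$. The Seiberg--Witten map
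\begin{gather*}
F:i\Omega^1\oplus\Gamma(S^+)\longrightarrow i\Omega^0\oplus i\Omega^+\oplus\Gamma(S^-),\\
F(a,\phi)=\big(d^*a,\ d^+a-q(\phi),\ D\phi+a\cdot\phi\big)
\end{gather*}
commutes with $I$. Here $q$ is the usual quadratic map.

\emph{From now on we restrict $F$ to $I$-invariant sections.} These are the sections of real vector bundles over $X/\iota$. The sign of $\hat\iota$ is immaterial, since multiplying spinors by $i$ identifies the two restrictions.

Fix $p>4$, and complete the source in $L^p_1$ and the target in $L^p$. Write $F=L+Q$, with $L=(d^*+d^+)\oplus D$ linear and $Q$ pointwise quadratic. The map $Q$ is compact because $L^p_1\subset C^0$ is compact. The operator $d^*+d^+$ is invertible because $X$ has no anti-invariant harmonic forms. The real index of $D$ on $I$-invariant spinors is the usual complex index $-\sigma(X)/8=0$.

Zeros of $F$ are smooth, and the Weitzenb\"ock formula gives
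\begin{equation}\label{weitz}
d^*d|\phi|^2\le-\tfrac12\,\mathrm{scal}\cdot|\phi|^2-c_0|\phi|^4
\end{equation}
with a universal constant $c_0>0$. By the maximum principle, $\sup|\phi|$ is bounded in terms of a lower bound for the scalar curvature. The equations then bound $a$, and next $\phi$, in $L^p_1$.

\begin{definition}
Choose a finite rank operator $\kappa$ so that $P=L+\kappa$ is invertible. Then $FP^{-1}$ is a compact perturbation of the identity with bounded zero set. Define $\deg X$ to be the absolute value of its Leray--Schauder degree on a ball containing all of the zeros.
\end{definition}

Changing $\kappa$ composes $FP^{-1}$ with a linear isomorphism of degree $\pm1$. The bounds above are uniform along a path of invariant metrics. So $\deg X$ depends only on the real spin manifold $X$.

\begin{lemma}\label{basic}
The integer $\deg X$ is odd. If $X$ has an invariant metric of positive scalar curvature, then $\deg X=1$.
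\end{lemma}

\begin{proof}
Let $a_\phi=(d^*+d^+)^{-1}(0,q(\phi))$. First deform the term $a\cdot\phi$ linearly to $a_\phi\cdot\phi$. This does not change the zero set. Then scale the term $q(\phi)$ in the second component of $F$ to zero. This only rescales the coordinate $a$ of each zero. We arrive at the map
\[(a,\phi)\longmapsto(d^*a,\ d^+a,\ D\phi+a_\phi\cdot\phi).\]
This map is odd, so it has odd degree by Borsuk's theorem.

If the scalar curvature is positive, then \eqref{weitz} shows that the origin is the only zero of $F$. The derivative $L$ is invertible there by the Lichnerowicz formula.
\end{proof}

\subsection{A product formula along $S^1\times S^2$}\label{gluesec}

The following is an analogue of the connected sum formulas in \cite{bauer,miyazawa}. Let $Z_0=S^1\times B^3$, with the involution rotating $S^1$ through the angle $\pi$.

\begin{proposition}\label{gluing}
Let $X$ be admissible. Suppose $X=Z_1\cup Z_2$, where $Z_1$ and $Z_2$ are invariant and meet along their common boundary, which is equivariantly identified with $\partial Z_0$. Then $X_1=Z_1\cup Z_0$ and $X_2=Z_2\cup Z_0$ are admissible, and
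\[\deg X=\deg X_1\cdot\deg X_2.\]
\end{proposition}

\begin{proof}
The spin structure and the lift extend uniquely from $\partial Z_0$ over $Z_0$. Neither $Z_0$ nor $\partial Z_0$ has anti-invariant real cohomology. By Mayer--Vietoris, the same holds for $Z_i$ and $X_i$. The map $H_2(Z_i)\to H_2(X_i)$ is onto, and the intersection form of $Z_i\subset X$ vanishes, so $b_2(X_i)=0$. Thus $X_i$ is admissible.

We will define nonnegative integers $d_0,d_1,d_2$ with
\begin{equation}\label{product}
\deg(Z_i\cup Z_{i'})=d_id_{i'}\qquad\text{for }(i,i')=(1,2),(1,0),(2,0),(0,0).
\end{equation}
(The orientation of $Z_0$ is irrelevant, as it has an equivariant reflection.) Since $Z_0\cup Z_0=S^1\times S^3$ has positive scalar curvature, this gives $d_0=1$ and proves the proposition. The four cases are identical, and we write out the first.

\smallskip
\emph{Step 1: the linear operators.}
Give $Z_i$ an invariant metric which is a product near the boundary, where it is standard with scalar curvature $2$. Attach a half-infinite cylinder to obtain $Z_i^\infty$. Let $t\ge0$ be the cylinder coordinate, extended by zero over $Z_i$. Let $X^T\cong X$ be obtained by gluing the regions $\{t\le T\}$ of $Z_1^\infty$ and $Z_2^\infty$, and put $X^\infty=Z_1^\infty\sqcup Z_2^\infty$.

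On the cylinder, $L$ has the form $\partial_t+B$ with $B$ self-adjoint and elliptic. The kernel of $B$ consists of anti-invariant harmonic forms and harmonic spinors on $S^1\times S^2$, so it is zero. Therefore $L:L^p_1\to L^p$ is Fredholm on $Z_i^\infty$, its kernel and cokernel decay exponentially, and its index adds under gluing; see \cite{lm} and \cite[Ch. 3]{donaldson}.

The kernel and cokernel of $d^*+d^+$ on $Z_i^\infty$ consist of anti-invariant $L^2$ harmonic forms. These inject into $H^*(Z_i;\R)$ by \cite[Prop. 4.9]{aps}, so $d^*+d^+$ is invertible. Additivity of the index, applied to $Z_0\cup Z_0$ and then to $X_i$, shows that $D$ has index zero on $Z_i^\infty$. So we may choose a finite rank operator $\kappa_i$ on spinors, with smooth compactly supported integral kernel, such that $P_i=L+\kappa_i$ is invertible. Put $\kappa=\kappa_1+\kappa_2$, and let $P^T=L+\kappa$ on $X^T$.

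For large $T$ the operator $P^T$ is invertible, with inverse bounded independently of $T$. To see this, split a section $f$ on $X^T$ into its restrictions $f_1,f_2$ to the two halves. Cut off $P_i^{-1}f_i$ in the region $T\le t\le 3T/2$ with slope $O(1/T)$, transplant to $X^T$, and add. This gives a right inverse up to an error of norm $O(1/T)$, and $P^T$ has index zero.

Conjugating $P^T$ by $e^{\delta t}$ changes it by an operator of norm $O(\delta)$. So for a fixed small $\delta\in(0,1)$, the inverses are also uniformly bounded in the norms weighted by $e^{\delta t}$. We choose one $\delta$ for all four cases of \eqref{product}.

\smallskip
\emph{Step 2: a common Banach space.}
Let $\mathcal B=\mathcal B_1\oplus\mathcal B_2$ be the target of $F$ on $X^\infty$, with the norm $\|f\|=\|e^{\delta t}f\|_{L^p}$. Regard sections on $X^T$ as sections on $X^\infty$ which vanish for $t>T$, and let $r_T$ be restriction to $\{t\le T\}$. For large $T\le\infty$, define
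\[\Phi^T:\mathcal B\to\mathcal B,\qquad\Phi^T(f)=(\kappa-Q)\big((P^T)^{-1}r_Tf\big).\]
Since $Q$ is pointwise quadratic,
\begin{equation}\label{quadratic}
\|(\kappa-Q)(u)-(\kappa-Q)(u')\|\le C\,(1+\|u\|+\|u'\|)\sup|u-u'|.
\end{equation}
The weighted space $L^p_1$ embeds compactly in the unweighted space $C^0$. Hence every $\Phi^T$ is compact, including $\Phi^\infty$.

The fixed points of $\Phi^T$ are the sections $P^Tu$, where $u$ is a zero of $F$ on $X^T$. For finite $T$, the map $\Phi^T$ takes values in the closed subspace of sections on $X^T$, and there $\mathrm{id}-\Phi^T=F(P^T)^{-1}$. By the reduction property of the degree, $\mathrm{id}-\Phi^T$ has degree $\pm\deg X$ on any ball containing its zeros.

\smallskip
\emph{Step 3: a uniform bound.}
Let $u=(a,\phi)$ be a zero of $F$ on $X^T$, lying in weighted $L^p_1$ if $T=\infty$. Constants below are independent of $T$. By \eqref{weitz}, $|\phi|^2\le C$. On the neck we have $(d^*d+1)|\phi|^2\le0$. Comparing with the function $C(e^{-t}+e^{t-2T})$ gives $|\phi|^2\le2Ce^{-t}$.

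It follows that $\|q(\phi)\|$ is bounded. By Step 1, so is $\|a\|$, and hence so is $\|a\cdot\phi\|$. Also $\|\kappa\phi\|$ is bounded. Thus all fixed points $(\kappa-Q)(u)$ of all the $\Phi^T$ lie in the interior of one ball $\mathcal U\subset\mathcal B$.

\smallskip
\emph{Step 4: passing to the limit.}
Let $f\in\overline{\mathcal U}$, and put $u=(P^\infty)^{-1}f$ and $u^T=(P^T)^{-1}r_Tf$. Let $\rho$ be a cutoff function of bounded slope, equal to $1$ for $t\le T-2$ and $0$ for $t\ge T-1$. Then $P^T(\rho u-u^T)$ is supported in $\{t\ge T-2\}$ and has unweighted $L^p$ norm $O(e^{-\delta T})$. By Step 1 and the Sobolev inequality,
\[\sup|u-u^T|\le\sup|u-\rho u|+\sup|\rho u-u^T|=O(e^{-\delta T}).\]
By \eqref{quadratic}, $\Phi^T\to\Phi^\infty$ uniformly on $\overline{\mathcal U}$. Since $\Phi^\infty$ is compact, $\mathrm{id}-\Phi^\infty$ is bounded away from zero on $\partial\mathcal U$. Hence it also has degree $\pm\deg X$.

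Finally, $\Phi^\infty$ is the product of a map on $\mathcal B_1$ and a map on $\mathcal B_2$, each defined using only the corresponding piece. Let $d_i$ be the absolute value of the degree of $\mathrm{id}-\Phi^\infty$ on $\mathcal B_i$. Then \eqref{product} holds.
\end{proof}

\subsection{The degree of a $2$-knot}\label{knotsec}

Let $K$ be a $2$-knot and let $\widetilde M(K)$ be the double cover of $M(K)$. It has exactly two spin structures. The deck transformation lifts with square $+1$ to the pulled-back one, and by Lemma \ref{oddlemma} it lifts with square $-1$ to the other. So $\widetilde M(K)$ is an admissible real spin manifold in exactly one way.

\begin{definition}
Set $\deg K=\deg\widetilde M(K)$.
\end{definition}

Note that $\deg K$ depends only on the oriented manifold $M(K)$, and not on which loop in it is the meridian. Proposition \ref{gluing} gives
\begin{equation}\label{sum}
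\deg(K\#K')=\deg K\cdot\deg K'.
\end{equation}

\begin{notation}
Let $k\subset S^3$ be the pretzel knot $P(-2,3,7)$. Its double branched cover is the Brieskorn sphere $\Sigma=\Sigma(2,3,7)$. As for any Montesinos knot, the covering involution $\tau$ preserves the Seifert fibration, reflects the base, and reverses the fibers. Let $M_\tau$ be the mapping torus of $\tau$. It has an orientation-reversing diffeomorphism because $\tau=\tau^{-1}$, so we need not specify orientations.
\end{notation}

Give $\Sigma$ a $\tau$-invariant Seifert metric as in \cite{moy}, with unit vertical vector field $e$. Mrowka, Ozsv\'ath and Yu solve the three-dimensional Seiberg--Witten equations using a Dirac operator of the form $D_\Sigma+c$, where $c$ is a real constant. The irreducible solutions form two copies of the space of effective orbifold divisors whose degree is less than half the canonical degree. For $\Sigma$ the canonical degree is $1/42$, so only the empty divisor occurs. Their results therefore specialize as follows.

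\begin{theorem}[\cite{moy}]\label{moythm}
The operator $D_\Sigma+c$ is invertible. Up to gauge, the Seiberg--Witten equations on $\Sigma$ formed with this operator have exactly two irreducible solutions. Both are nondegenerate. The spinor of one lies in the $+i$ eigenbundle of Clifford multiplication by $e$, and the spinor of the other lies in the $-i$ eigenbundle.
\end{theorem}

The manifold $M_\tau$ is obtained by surgery on the $2$-twist-spin of $k$ \cite{zeeman}, for which Miyazawa's invariant is $3$ \cite{miyazawa}. We need slightly less, and we prove it directly from our definition.

\begin{proposition}\label{computation}
If $K$ is a $2$-knot with $M(K)\cong M_\tau$, then $\deg K\ge3$.
\end{proposition}

\begin{proof}
We have $\widetilde M(K)=\Sigma\times\R/2\Z$ and $\iota(y,\theta)=(\tau y,\theta+1)$. Since $\tau$ is a half turn about its fixed circle, its spin lift $\hat\tau$ has square $-1$. So the relevant spin structure is the one pulled back from $\Sigma$.

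Deform the Dirac operator $\partial_\theta+D_\Sigma$ to $\partial_\theta+D_\Sigma+sc$, for $s\in[0,1]$. This deformation commutes with $I$ and $j$. We claim that, for each $s$, the zeros of $F$ are independent of $\theta$.

If $\phi=0$, then $a=0$. Otherwise, lift the zero to $\Sigma\times\R$ and put it in temporal gauge. It becomes a gradient trajectory of the Chern--Simons--Dirac functional which is periodic up to gauge. The functional is gauge invariant because $b_1(\Sigma)=0$, so the trajectory is constant. An irreducible configuration has trivial stabilizer. Hence $(a,\phi)$ is obtained from a three-dimensional solution in Coulomb gauge by a gauge transformation $h$ of $\widetilde M(K)$. The equation $d^*a=0$ shows that $h^{-1}dh$ is harmonic, and up to sign it is the harmonic part of $a$. That part vanishes because $a$ is anti-invariant. So $h$ is constant, which proves the claim.

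The three-dimensional Weitzenb\"ock formula now bounds the zeros uniformly in $s$, so we may compute the degree at $s=1$. By Theorem \ref{moythm}, the irreducible solutions in Coulomb gauge form two circles, each an orbit of the constant gauge transformations. The map $j$ exchanges the eigenbundles of $e$ because it is antilinear, and $\hat\tau$ exchanges them because $\tau$ reverses $e$. So $I$ preserves each circle. Being antilinear, it has two fixed points on each. Thus $F$ has five zeros: the origin and four others.

The origin is nondegenerate because $D_\Sigma+c$ is invertible. At any other zero the extended three-dimensional Hessian is invertible, and hence so is its sum with $\partial_\theta$. So an element of $\ker dF$ is an infinitesimal gauge transformation $(-d\xi,\xi\phi)$, with $\xi$ an imaginary function. Then $d^*d\xi=0$, so $\xi$ is constant. Both $\phi$ and $\xi\phi$ are fixed by the antilinear map $I$, so $\xi=0$. Since the index is zero, all five zeros are nondegenerate.

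The symmetry $(a,\phi)\mapsto(-a,j\phi)$ permutes the four irreducible zeros cyclically. The map $FL^{-1}$ is equivariant for the corresponding linear symmetry of its domain, so these zeros have equal local degrees. Therefore $\deg K=|1\pm4|\ge3$.
\end{proof}

\section{Proof of Theorems \ref{easytheorem} and \ref{maintheorem}}\label{proofsec}

The argument has three parts.
\begin{enumerate}[1.]
\item Choose a new meridian in $M_\tau$ to get a $2$-knot $K$ in the standard $S^4$ with $\deg K\ge3$ and $\pi(K)/\nc{\mu^4}=\Z/4$.
\item Show that inserting copies of $K$ along a loop of order four does not change the topological type.
\item Show that inserting $n$ copies forces a cover of fixed finite degree to have Seiberg--Witten degree at least $3^n$.
\end{enumerate}

\subsection{Construction of the companion knot}

Up to mirror image, $k$ is the closure of the $3$-braid $(\sigma_1\sigma_2)^5\sigma_1^2$. This braid is conjugate to
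\[\beta\,(\sigma_1\sigma_2)^6,\qquad\text{where }\beta=\sigma_1\sigma_2^{-1}.\]
So $k$ is obtained from the closure of $\beta$, which is an unknot, by two full twists along the braid axis $\alpha$.

The suspension flow of $\tau$ is a circle action on $M_\tau$ with orbit space $S^3$. It is free over the complement of $k$, and the preimage of $\nu(k)$ is a copy of $T^2\times D^2$. Let $z$ be the class of a free orbit, and let $\epsilon:\pi_1(M_\tau)\to\Z$ be the projection with kernel $\pi_1(\Sigma)$. Then $z$ is central and $\epsilon(z)=2$. The quotient
\[O=\pi_1(M_\tau)/\langle z\rangle\]
is the group of $k$ modulo the squares of the meridians, and $\pi_1(\Sigma)$ maps isomorphically onto the subgroup of $O$ of even-length words in the meridians.

The axis $\alpha$ links $k$ three times, so $\epsilon$ is odd on any section of the circle bundle over $\alpha$. Choose a section $g$ with $\epsilon(g)=1$.

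\begin{lemma}\label{group}
We have $\pi_1(M_\tau)/\nc{g^4}\cong\Z/4$, generated by $g$.
\end{lemma}

\begin{proof}
Let $x_1,x_2,x_3$ be the meridians of the strands of the braid, taken to be involutions. We may base $g$ so that it maps to $x=x_1x_2x_3$ in $O$. The even subgroup of $\Z/2*\Z/2*\Z/2$ is generated by $y=x_1x_2$ and $w=x_2x_3$. The Artin action is
\[\sigma_1:(y,w)\mapsto(y,\,yw),\qquad\sigma_2^{-1}:(y,w)\mapsto(yw,\,w).\]
Hence $\beta(y)=y^2w$ and $\beta(w)=yw$. A full twist acts as conjugation by $x^{\pm1}$. So the relations of $O$ say that applying $\beta$ to any word has the same effect as conjugating it by $x^{\pm2}$, for one fixed choice of sign.

Let $A$ be the image of $\pi_1(\Sigma)$ in $\pi_1(M_\tau)/\nc{g^4}$. Conjugation by $x^4$ is trivial on $A$, so in $A$ we have
\[w=\beta^2(w)=y^2w\,yw.\]
This gives $w=y^{-3}$, so $A$ is cyclic. Since $x^2$ is an even word, conjugation by $x^2$ is an inner automorphism of $A$, and is therefore trivial. Hence $w=\beta(w)=yw$. So $y=w=1$ and $A$ is trivial. The lemma follows because $\epsilon(g)=1$.
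\end{proof}

In particular, surgery on $g$ turns $M_\tau$ into a homotopy $4$-sphere. To see that it is standard we use a symmetry of Montesinos twins, which goes back to \cite{pao,montesinos}; see also \cite{plotnick}. If $\partial N=T^3$ and $u\in H_1(\partial N)$ is primitive, let $N(u)$ be the union of $N$ and $T^2\times D^2$ in which $u$ bounds the disk factor.

\begin{lemma}\label{twin}
Let $N$ be a compact oriented $4$-manifold with $\partial N=T^3$, and let $u,v$ be part of a basis of $H_1(\partial N)$. For suitable framings, surgery on the loop $v$ in $N(u)$ and surgery on the loop $v$ in $N(u\pm2v)$ give diffeomorphic manifolds.
\end{lemma}

\begin{proof}
Write $\partial N=T^2\times S^1$, with $u,v$ a basis of $H_1(T^2)$. For any basis $r,s$ of $H_1(T^2)$, let $V_r$ be the solid torus bounded by $T^2$ with meridian $r$. Then $N(r)=N\cup(V_r\times S^1)$. Let $N(r;s)$ be the result of surgery on the core of $V_r\times\pt$, framed using the longitude $s$ and the $S^1$ direction. Since $\pi_1(SO(3))=\Z/2$, we have $N(r;s)\cong N(r;s\pm2r)$.

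Attaching a $2$-handle along the core of $V_r$ with framing $s$ gives a cobordism $U$ rel boundary from $V_r$ to $V_s$. Upside down, $U$ is obtained by attaching a $2$-handle along the core of $V_s$ with framing $r$. The double of $U$ along $V_s$ is $V_r\times[0,1]$ surgered along the core of its middle level. Hence $N(r;s)$ is the union of $N$ with the double of $U$ along $V_r\sqcup V_s$. This description is symmetric in $r$ and $s$, so $N(r;s)\cong N(s;r)$. Therefore
\[N(u;v)\cong N(v;u)\cong N(v;u\pm2v)\cong N(u\pm2v;v).\qedhere\]
\end{proof}

\begin{proposition}\label{companion}
There is a $2$-knot $K$ in the standard $S^4$ with $\deg K\ge3$ and $\pi(K)/\nc{\mu^4}\cong\Z/4$.
\end{proposition}

\begin{proof}
Let $N$ be the complement in $M_\tau$ of the preimage of $\nu(\alpha)$. Then $H_1(\partial N)$ has a basis $u,v,z$, where $M_\tau=N(u)$, the class $u$ projects to the meridian of $\alpha$, and $v$ is a parallel of $g$ projecting to the Seifert longitude of $\alpha$.

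The circle action extends from $N$ to $M'=N(u\pm2v)$, freely on the new $T^2\times D^2$. The orbit space changes by $\pm1/2$ surgery on $\alpha$. Choose the sign that removes the two full twists from $k$. The exterior of $k$ then becomes the exterior of an unknot. The part of $M'$ lying over this solid torus is a principal circle bundle, and hence is $T^2\times D^2$.

The part of $M'$ over $\nu(k)$ has not changed, so $M'$ is the union of two copies of $T^2\times D^2$. The two classes which bound disk factors lie in a rank two summand of $H_1(T^3)$. It follows that $M'\cong S^1\times Y'$, where $Y'$ is a union of two solid tori. In particular, $\pi_1(M')$ is abelian.

By Lemma \ref{twin}, some surgery on $v\subset M'$ is diffeomorphic to a surgery on $g\subset M_\tau$. By Lemma \ref{group}, this manifold is simply connected. So $v$ generates $\pi_1(M')=\Z\times\pi_1(Y')$. This forces $Y'=S^3$, and $v$ is homotopic, hence isotopic, to $S^1\times\pt$. Surgery on this circle with either framing gives the standard $S^4$.

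Thus a surgery on $g\subset M_\tau$ gives the standard $S^4$. Let $K$ be the belt sphere of this surgery. Then $M(K)\cong M_\tau$, and the meridian of $K$ is $g$. Now apply Proposition \ref{computation} and Lemma \ref{group}.
\end{proof}

\begin{notation}
Let $K_n$ be the connected sum of $n$ copies of this knot $K$. By \eqref{sum} and van Kampen's theorem,
\begin{equation}\label{kn}
\deg K_n\ge3^n\qquad\text{and}\qquad\pi(K_n)/\nc{\mu^4}\cong\Z/4.
\end{equation}
\end{notation}

\subsection{Proof that the topological type is unchanged}

We start from a concordance and improve its exterior to an $s$-cobordism. Kim and Ruberman \cite{kr} use surgery over cyclic groups in a similar way.

\begin{proposition}\label{top}
Let $W$ be a compact connected oriented $4$-manifold, and let $\gamma$ be a framed loop of order four in $\pi_1(W)$. Then there is a simple homotopy equivalence $W[K_n]\to W$ which is the identity on $W\setminus\nu(\gamma)$, and $W[K_n]$ is $s$-cobordant to $W$ rel boundary. If $\pi_1(W)$ is an extension of $\Z$ by a finite normal subgroup, then $W[K_n]$ is homeomorphic to $W$ rel boundary.
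\end{proposition}

\begin{proof}
By Kervaire \cite{kervaire}, $K_n$ is concordant to the unknot. Let $C\subset S^4\times[0,1]$ be the exterior of a concordance. Its boundary consists of the bottom $E(K_n)$, the side $S^1\times S^2\times[0,1]$, and the top $S^1\times B^3$. Since $C$ is a homology circle and $S^1\times B^3$ is aspherical, the identity on the side and top extends to a degree one map
\[h:C\to S^1\times B^3\times[0,1]\]
taking bottom to bottom.

The manifold $C$ is stably framed. The target deformation retracts to its side and top, so it has a stable framing which agrees there with that of $C$. This makes $h$ a normal map. Glue it to the identity of $(W\setminus\nu(\gamma))\times[0,1]$. We obtain a degree one normal map $H$ from a cobordism between $W[K_n]$ and $W$ to $W\times[0,1]$. Call its restriction to the bottom $f:W[K_n]\to W$.

In $\pi_1(W[K_n])$ we have $\mu^4=\gamma^4=1$. By \eqref{kn}, the image of $\pi(K_n)$ is generated by $\gamma$. So the map
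\[\pi_1(W)=\pi_1(W\setminus\nu(\gamma))\to\pi_1(W[K_n])\]
is onto. It has $f_*$ as a left inverse, so $f_*$ is an isomorphism.

Also by \eqref{kn}, the $4$-fold cyclic branched cover of $K_n$ is simply connected. It has Euler characteristic two, so it is a homotopy sphere. By Alexander duality the $4$-fold cyclic cover of $E(K_n)$ is a homology circle, with first homology generated by the lift of $\mu^4$. Hence the bottom of $h$ is a $\Z[\Z/4]$-homology equivalence.

By excision, the surgery kernels of $f$ and $H$ are induced from those of $h$ along the ring homomorphisms
\[\Z[\Z]\to\Z[\Z/4]\to\Z[\pi_1(W)].\]
So $f$ is a homotopy equivalence. It is simple because its torsion comes from $\mathrm{Wh}(\Z/4)=0$ \cite{milnor}. Over $\Z[\Z/4]$, the quadratic kernel of $h$ \cite{ranicki} has contractible boundary. It therefore defines a class in $L^s_5(\Z[\Z/4])$, whose image in $L_5^s(\Z[\pi_1(W)])$ is the surgery obstruction of $H$. But $L_5^s(\Z[\Z/4])=0$ \cite{wallforms}. So $H$ is normally cobordant rel boundary to a simple homotopy equivalence \cite[Ch. 6]{wallbook}, whose domain is the desired $s$-cobordism.

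The last statement is the topological $s$-cobordism theorem \cite[Thm. 7.1A]{fq}, which holds in this dimension for poly-(finite or cyclic) fundamental groups.
\end{proof}

\subsection{Proof that the smooth type changes}

\begin{proposition}\label{smooth}
Let $W$ be a closed connected spin $4$-manifold with $\chi(W)=0$ and $b_1(W)=1$. Let $\gamma$ be a framed loop of order four in $\pi_1(W)$. Suppose there is a homomorphism $\psi$ from $\pi_1(W)$ onto a finite group $G$ so that the following hold:
\begin{itemize}
\item $\psi(\gamma)$ has order four,
\item the cover of $W$ corresponding to $\ker\psi$ has first Betti number one.
\end{itemize}
Then the manifolds $W[K_n]$ represent infinitely many diffeomorphism types. For $n\ge1$, none of them admits a metric of positive scalar curvature.
\end{proposition}

\begin{proof}
Both spin structures on $\partial E(K_n)$ extend over $E(K_n)$, so $W[K_n]$ is spin. Use the homotopy equivalence of Proposition \ref{top} to regard $\psi$ as defined on $\pi_1(W[K_n])$. Let
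\[\widehat X_n\to X_n\to\overline X_n\to W[K_n]\]
be the covers corresponding to the subgroups $1\subset\langle\psi(\gamma)^2\rangle\subset\langle\psi(\gamma)\rangle$ of $G$. We have $b_1(\widehat X_n)=1$, and hence $b_1(\overline X_n)=1$. By Lemma \ref{oddlemma}, $X_n$ is an admissible real spin manifold.

The image of $\pi(K_n)$ in $G$ is generated by $\psi(\mu)=\psi(\gamma)$. So $E(K_n)$ lifts to $\overline X_n$, and the preimage of this lift in $X_n$ is the connected double cover of $E(K_n)$. On the boundary of that double cover, the involution rotates the circle factor of $S^1\times S^2$ through the angle $\pi$. By Proposition \ref{gluing},
\[\deg X_n=\deg K_n\cdot\deg X_n'\]
for an admissible real spin manifold $X_n'$. The second factor is odd by Lemma \ref{basic}, and in particular nonzero. So \eqref{kn} gives
\[\deg X_n\ge3^n.\]
Together with Lemma \ref{basic}, this rules out positive scalar curvature for $n\ge1$.

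A closed $4$-manifold has only finitely many connected covers with $|G|/2$ sheets. Each has finitely many orientations, deck transformations and spin structures. So only finitely many integers occur as degrees of admissible real spin manifolds obtained from it in this way, and this finite set is a diffeomorphism invariant. For $W[K_n]$ the set contains an integer which is at least $3^n$. Therefore each diffeomorphism type occurs for only finitely many $n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{easytheorem} and \ref{maintheorem}]
Suppose first that $J$ satisfies (i). Let $\gamma\subset E(J)$ represent an element of order four in the commutator subgroup. Let $J_n=J[K_n]$ be the satellite of Construction \ref{satellite}, which lies in the standard $S^4$.

By Proposition \ref{top}, $E(J_n)$ is homeomorphic to $E(J)$ rel boundary. Extending over the tubular neighborhoods gives an orientation-preserving homeomorphism of $S^4$ taking $J_n$ to $J$. Any such homeomorphism is isotopic to the identity, by the stable homeomorphism theorem \cite{quinn} and the Alexander trick. So $J_n$ is topologically isotopic to $J$.

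Since the commutator subgroup of $\pi(J)$ is finite, some power $\mu^m$ with $m\ge1$ is central. The group $G=\pi(J)/\langle\mu^m\rangle$ is finite, the commutator subgroup injects into it, and the corresponding cover of $M(J)$ has fundamental group $\Z$. By Proposition \ref{smooth}, the manifolds $M(J_n)=M(J)[K_n]$ represent infinitely many diffeomorphism types. Hence so do the exteriors $E(J_n)$.

Now let $J^0$ be the $3$-twist-spun trefoil. By Zeeman \cite{zeeman}, $M(J^0)$ is the mapping torus of the deck transformation of the $3$-fold branched cover of the trefoil, which is $S^3/Q_8$. So $J^0$ satisfies (i), with $m=3$. This proves Theorem \ref{easytheorem}.

Finally, suppose $J=J^0\#J'$ as in (ii), and take $\gamma\subset E(J^0)$ as above. The exterior $E(J)$ is the union of $E(J^0)$ and $E(J')$ along a copy of $S^1\times D^2$ in their boundaries. The homeomorphism $E(J^0)[K_n]\to E(J^0)$ thus extends by the identity on $E(J')$, and $J[K_n]$ is topologically isotopic to $J$.

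Let $\psi:\pi(J)\to\pi(J^0)/\langle\mu^3\rangle$ be the map which abelianizes $\pi(J')$. The corresponding cover of $M(J)$ is obtained from that of $M(J^0)$ by replacing a neighborhood of each lift of the meridian by the $3$-fold cyclic cover of $E(J')$. Each new piece is a rational homology circle, so the first Betti number is still one. Proposition \ref{smooth} applies again, and completes the proof of Theorem \ref{maintheorem}.
\end{proof}

\begin{remark}
Attach $S^2\times D^2\times[0,1]$ to the $s$-cobordism between $E(J[K_n])$ and $E(J)$. The result is an $h$-cobordism from $S^4$ to itself, which is $S^4\times[0,1]$ because every homotopy $5$-sphere is standard. So each of our knots is joined to $J$ by a smooth concordance whose exterior is an $s$-cobordism.
\end{remark}

\section{Smooth structures on closed $4$-manifolds}\label{closedsec}

Propositions \ref{top} and \ref{smooth} do not require $W$ to come from a knot. Applied to products, they give exotic closed orientable $4$-manifolds with second Betti number zero.

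\begin{theorem}\label{closedtheorem}
Let $Y$ be a spherical $3$-manifold whose fundamental group has order divisible by four. Then $S^1\times Y$ admits infinitely many pairwise nondiffeomorphic smooth structures which carry no metric of positive scalar curvature.
\end{theorem}

\begin{proof}
The group $G=\pi_1(Y)$ acts freely on $S^3$, so its Sylow $2$-subgroups are cyclic or generalized quaternion. Hence some loop $\gamma\subset\pt\times Y$ has order four. The manifold $W=S^1\times Y$ is spin, with $\chi(W)=0$ and $b_1(W)=1$. The projection $\psi:\Z\times G\to G$ corresponds to the cover $S^1\times S^3$.

By Proposition \ref{top}, every $W[K_n]$ is homeomorphic to $W$. By Proposition \ref{smooth}, the manifolds $W[K_n]$ with $n\ge1$ represent infinitely many diffeomorphism types, and none admits positive scalar curvature.
\end{proof}

\end{document}
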